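\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title{Counting solvable Artin $L$-functions of small conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
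We prove that the number of irreducible Artin $L$-functions with solvable Galois group and conductor at most $X$, all degrees taken together, is bounded by a fixed power of $X$. For monomial ones we find exact exponents. In fixed degree, $O(N^{1+\epsilon})$ of them have conductor $N$, and the exponent $1$ is optimal. In large $2$-power degree $n$, the subnormally monomial ones of root conductor at most $B$ number $B^{(3/2+o(1))n}$ for large $B$. Only the upper bound in this last result uses the Riemann hypothesis for Dedekind zeta functions.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Overview}
\label{overview}

An irreducible continuous character $\chi$ of $\G=\Gal(\overline{\Q}/\Q)$ has an Artin $L$-function, a degree $n=\chi(e)$, a conductor $D_\chi$, and a root conductor $D_\chi^{1/n}$. Jones and Roberts \cite{JR} sort these $L$-functions by Galois type. For each type they bound the root conductor from below, and for many small types they list all $L$-functions up to a cutoff $B$. They expect that root conductors do not accumulate below $\Omega=8\pi e^\gamma$. Further out they do accumulate, because of class field towers \cite{PM}.

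This paper is about the length of such lists when the type is allowed to vary. Every degree already contains infinitely many types, so bounds for one type at a time do not suffice. We ask two questions.
\begin{itemize}
\item[\textbf{1}:] Is the number of irreducible Artin $L$-functions of conductor at most $X$, in all degrees together, bounded by a power of $X$?
\item[\textbf{2}:] What are the exact exponents, in fixed degree and in large degree?
\end{itemize}
We work with \emph{solvable} characters, meaning those which factor through a solvable group. A character is \emph{monomial} if it is induced from a linear character of some number field $K$. It is \emph{subnormally monomial} if $K$ can be reached from $\Q$ by a tower of cyclic extensions. This last class contains all irreducible characters of nilpotent and of metabelian groups. Write
\[
\cL_n^{\rm sub}(B)\subseteq\cL_n^{\rm mon}(B)\subseteq\cL_n^{\rm sol}(B)
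\]
for the sets of subnormally monomial, solvable monomial, and solvable irreducible characters of degree $n$ and root conductor at most $B$.

Theorem~\ref{main} answers \textbf{1} positively for all solvable types. In particular, for an absolute constant $c$,
\[
|\cL_n^{\rm sol}(B)|\le B^{cn}\qquad\mbox{for all $n\ge1$ and $B\ge1$.}
\]
For \textbf{2} in fixed degree, Theorems~\ref{fixedupper} and~\ref{fixedlower} say that $O_{n,\epsilon}(N^{1+\epsilon})$ solvable monomial characters have conductor exactly $N$, and that the exponent $1$ is optimal for every $n$. The same proof shows that $O_{n,\epsilon}(N^{1/2+\epsilon})$ solvable fields of degree $n$ have discriminant $\pm N$. These theorems also give
\[
B^{1.7n}\le|\cL_n^{\rm sub}(B)|\le|\cL_n^{\rm mon}(B)|\le B^{(2+\epsilon)n}\qquad\mbox{for $B\ge B_0(n,\epsilon)$.}
\]
The exponent drops when the limits are taken in the other order. Theorem~\ref{large} gives
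\[
B^{(3/2-\epsilon)n}\le|\cL_n^{\rm sub}(B)|\le B^{(3/2+\epsilon)n}\qquad\mbox{for $B\ge B_0(\epsilon)$ and $n=2^k\ge n_0(B,\epsilon)$.}
\]
This last upper bound uses the Riemann hypothesis for Dedekind zeta functions. A recent preprint of Liu, building on work of OpenAI, presents a proof of that hypothesis \cite[Theorem~1.1]{Liu}; we keep it as an explicit assumption. All our other results are unconditional. We do not settle the expectation about $\Omega$, we do not treat nonsolvable types, and our exact exponents are for monomial types only.

Finiteness for bounded degree and conductor is due to Anderson, Blasius, Coleman, and Zettler \cite{ABCZ}. Earlier counts mostly concern small degree. Degree two is studied by Duke \cite{Duke}, Michel and Venkatesh \cite{MV}, and Rohrlich \cite{Roh}. Leshin \cite{Les} bounds solvable characters of degree three and prime power conductor, and Lee \cite{Lee} counts algebraic tori by conductor. For fields, the general bounds of \cite{EV,Cou,LOT} have exponents growing with the degree, while Lemke Oliver \cite{LO} obtains bounded exponents for primitive solvable fields. Kl\"uners \cite{Kl} proved the bound $N^{1/2+\epsilon}$ for quartic $S_4$-fields. Our main device is an induction which alternates between fields and monomial characters: a primitive solvable extension which is not doubly transitive is determined by a monomial character whose conductor is at most the square root of its discriminant.

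Section~\ref{background} collects background. Sections~\ref{monomial} and~\ref{general} treat \textbf{1}, first for monomial and then for general solvable types. Sections~\ref{fixed} and~\ref{asymp} treat the two halves of \textbf{2}.

\section{Conductors and solvable extensions}
\label{background}

\subsection{Number fields}
For a number field $K$ we write $n_K$, $D_K$, $h_K$, $R_K$, and $\G_K$ for its degree, absolute discriminant, class number, regulator, and absolute Galois group. The norm of an ideal $\ff$ is $|\ff|$. Minkowski's bound gives
\begin{equation}
\label{mink}
D_K\ge3^{n_K/2}\qquad\mbox{for $K\ne\Q$.}
\end{equation}
For $K\neq\Q$, the residue of $\zeta(K,s)$ at $s=1$ is at most $(e\log D_K/(2n_K-2))^{n_K-1}$ \cite{Lou}. Also $R_K$ has an absolute positive lower bound \cite{Zim}. So the class number formula gives, with $C$ depending only on $\epsilon>0$,
\begin{equation}
\label{hR}
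h_K,\ R_K\ \le\ C^{n_K}D_K^{1/2+\epsilon}.
\end{equation}
For $s>1$ one has $\sum_\ff|\ff|^{-s}\le\zeta(s)^{n_K}$. Hence at most $\zeta(s)^{n_K}Y^s$ ideals have norm at most $Y$.

\subsection{Conductor relations}
For an Artin character $\theta$ of $\G_K$ with conductor ideal $\ff(\theta)$, put $D_\theta=D_K^{\theta(e)}|\ff(\theta)|$. This quantity takes sums to products and is unchanged by induction. For the permutation character of $L/K$ it is $D_L$.

The exponent of a prime in $\ff(\theta)$ is a combination of the numbers $\theta(e)-\re\theta(g)$, with nonnegative coefficients depending only on the ramification groups. This gives the comparison underlying \cite[\S4]{JR}.

\begin{lemma}
\label{condrel}
Let $\phi$ and $\theta$ be characters of $\Gal(M/K)$. If $\phi(e)-\re\phi(g)\le a(\theta(e)-\re\theta(g))$ for all $g$, then $|\ff(\phi)|\le|\ff(\theta)|^a$. If also $\phi(e)\le a\theta(e)$, then $D_\phi\le D_\theta^a$.
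\end{lemma}

\subsection{Linear characters}
Let $\iota(\ff)\le|\ff|$ be the index of the image of $\cO_K^\times$ in $(\cO_K/\ff)^\times$. By class field theory, the number of linear characters of $\G_K$ with conductor dividing $\ff$ is at least $\iota(\ff)$ and at most
\begin{equation}
\label{ray}
2^{n_K}h_K\,\iota(\ff).
\end{equation}

\begin{lemma}
\label{linear}
There is an absolute constant $c_1$ such that, for all $K$ and $X\ge1$, at most $X^{c_1}$ linear characters $\lambda$ of $\G_K$ have $D_\lambda\le X$.
\end{lemma}

\begin{proof}
If $X<3$, only the trivial character of $\G$ can occur. Otherwise we may assume $D_K\le X$. Then $n_K=O(\log X)$ by \eqref{mink}. So both \eqref{ray} and the number of possible conductors are $X^{O(1)}$.
\end{proof}

\subsection{Primitive solvable extensions}
\label{primext}
Extensions of $K$ are counted up to $K$-isomorphism. An extension is \emph{solvable} if its normal closure has solvable group. It is \emph{primitive} if it is nontrivial and has no proper intermediate field.

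Let $L/K$ be primitive and solvable of degree $m$, with normal closure $M$ and group $G$. Then $G=V\rtimes H$ and $L=M^H$. Here $V$ is elementary abelian of order $m=p^k$ and is the unique minimal normal subgroup, while $H$ acts faithfully and irreducibly on $V$. All complements to $V$ are conjugate, so $M$ determines $L$. Conversely, every solvable group with a self-centralizing minimal normal subgroup has this form \cite[II.3]{Hup67}.

Let $O$ be an orbit of $H$ on the nontrivial elements of the dual group $\widehat V$, and let $\lambda\in O$. Extend $\lambda$ to $VH_\lambda$ trivially on the stabilizer $H_\lambda$, and induce to get an irreducible character $\phi_O$ of $G$ of degree $|O|$. Fourier expansion on $V$ shows that the permutation character of $L/K$ is $1+\sum_O\phi_O$. Therefore
\begin{equation}
\label{orbitprod}
D_L/D_K=\prod_OD_{\phi_O}.
\end{equation}
Each $\phi_O$ is nontrivial on $V$ and so is faithful. There is a single orbit exactly when $G$ is doubly transitive. Taking the smallest factor in \eqref{orbitprod} proves the following.

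\begin{lemma}
\label{halving}
If $G$ is not doubly transitive, then $L$ is determined by a solvable extension $F/K$ of degree less than $m$ together with a linear character $\lambda$ of $\G_F$ satisfying $D_\lambda\le(D_L/D_K)^{1/2}$. Both $F$ and $\lambda$ are unramified wherever $L/K$ is.
\end{lemma}

The doubly transitive case is governed by a theorem of Huppert \cite{Hup57}. Either $m\in\{3^2,5^2,7^2,11^2,23^2,3^4\}$, or $V=\F_m$ and $H$ consists of semilinear maps $x\mapsto ax^\sigma$. In the semilinear case we put
\begin{equation}
\label{semilinear}
U=H\cap\F_m^\times,\qquad t=|H/U|,\qquad E=M^{VU}.
\end{equation}
Then $t$ divides $k$, and both $E/K$ and $M^V/E$ are cyclic.

\section{Monomial types in all degrees}
\label{monomial}

In this section and the next, implied constants are absolute. Any nontrivial extension $L/K$ has $D_L\ge D_K^2$. Hence $D_L/D_K\ge3$ and $D_L\le(D_L/D_K)^2$.

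\subsection{Doubly transitive extensions}

\begin{lemma}
\label{twotrans}
There is an absolute constant $c_2$ such that every $K$ has at most $X^{c_2}$ doubly transitive solvable extensions $L$ with $D_L/D_K\le X$.
\end{lemma}

\begin{proof}
We may assume $X\ge3$, and then $m=O(\log X)$ by \eqref{mink}. A nonidentity element of $G$ fixes at most $m/2$ points. So Lemma~\ref{condrel} gives $D_\phi\le D_L^{4\phi(e)/m}\le X^{8\phi(e)/m}$ for each character $\phi$ of $G$.

In the six exceptional degrees, $|G|$ is bounded. Then $M$ is reached by boundedly many cyclic steps, and Lemma~\ref{linear} allows $X^{O(1)}$ choices for each step. In the semilinear case, Lemma~\ref{linear} allows $X^{O(1)}$ choices for $E$ and then for $M^V$. Every subgroup of $H$ has two generators, so there are at most $|H|^2\le m^4$ choices for the subfield $M^{VH_\lambda}$. Finally there are $X^{O(1)}$ choices for its character $\lambda$, which determines $M$.
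\end{proof}

\subsection{The induction}

\begin{lemma}
\label{pairs}
There is an absolute constant $c_3$ such that, for all $K$ and $X\ge1$, there are at most $X^{c_3}$ pairs $(F,\lambda)$ with $F/K$ solvable, $\lambda$ a linear character of $\G_F$, and $D_\lambda\le X$.
\end{lemma}

\begin{proof}
Put $b=\max(c_1,2c_2)$ and fix $s>b$ so large that $6s(s-b)^{-1}3^{-(s-b)/2}\le1/2$. We prove by induction on $m$ that, for every $K$,
\begin{equation}
\label{contraction}
\sum_L(D_L/D_K)^{-s}\le\frac12,
\end{equation}
where $L/K$ runs over primitive solvable extensions of degree at most $m$. For $m=1$ the sum is empty.

Assume \eqref{contraction} for $m-1$. A solvable extension $F/K$ of degree less than $m$ is a tower of primitive solvable steps of degree less than $m$. The ratios of discriminants multiply along the tower. Summing over towers of every length gives
\[
\sum_F(D_F/D_K)^{-s}\le1+\tfrac12+\tfrac14+\cdots=2.
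\]
By Lemma~\ref{linear}, at most $2W^{s+c_1}$ pairs $(F,\lambda)$ have $[F:K]<m$ and $D_\lambda\le W$.

Now take $W=X^{1/2}$ and apply Lemmas~\ref{halving} and~\ref{twotrans}. The number of primitive solvable $L/K$ of degree at most $m$ with $D_L/D_K\le X$ is at most $3X^{(s+b)/2}$, and it is zero for $X<3$. So the sum in \eqref{contraction} is at most
\[
s\int_3^\infty3X^{(s+b)/2}\,X^{-s-1}\,dX=\frac{6s}{s-b}\,3^{-(s-b)/2}\le\frac12.
\]
This completes the induction. The bound $2W^{s+c_1}$ is independent of $m$, and there is at most one pair when $W<3$. The lemma follows.
\end{proof}

\section{General solvable types}
\label{general}

Every irreducible character is induced from a primitive one, meaning one not induced from any proper subgroup. The obvious monomial character attached to a primitive solvable character of degree $d$ has degree $d^2$, which is too large for us. We use the structure theory of solvable linear groups \cite{Sup} to replace $d^2$ by $O(d)$.

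\subsection{Tensor factors}

\begin{lemma}
\label{tensor}
Let $\theta$ be a primitive irreducible character of degree $d>1$ of a finite solvable group. Its projective representation is a tensor product of projective representations $\rho_i$ of degrees $d_i>1$ with the following properties.
\begin{enumerate}
\item The image of $\rho_i$ is a group $G_i=V_i\rtimes H_i$ as in \S\ref{primext}, with $|V_i|=d_i^2$. Commutators of lifts give a nondegenerate $H_i$-invariant pairing on $V_i$.
\item Up to equivalence, at most $d_i^2$ such $\rho_i$ have a given kernel.
\item If $g$ does not act as a scalar, then $|\theta(g)|\le d/\sqrt2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V_1$ be a minimal normal subgroup of the projective image. It is abelian. By primitivity, a normal subgroup whose lifts commute is trivial, so the commutator pairing on $V_1$ is nondegenerate. Hence $|V_1|=d_1^2$, and the lifts of $V_1$ span an algebra $M_{d_1}(\C)$ normalized by the group. This splits off a tensor factor $\rho_1$ of degree $d_1$. The other factor is again primitive, and we iterate. The group $V_i$ is its own centralizer in ${\rm PGL}_{d_i}(\C)$, which gives (1).

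The pairing determines the restriction of $\rho_i$ to $V_i$, and there are at most $|\Hom_{H_i}(V_i,\widehat V_i)|\le|V_i|$ invariant pairings. Two extensions of this restriction to $G_i$ differ by a cocycle $H_i\to V_i$. It is a coboundary because complements are conjugate. This gives (2).

Conjugation by $\rho_i(g)$ permutes the lines of $M_{d_i}(\C)$ spanned by lifts of elements of $V_i$. Its trace is zero if $\rho_i(g)$ is a nonidentity element of $V_i$. If $\rho_i(g)\notin V_i$, at most half of the lines are fixed. The product of these traces over $i$ is $|\theta(g)|^2$, which gives (3).
\end{proof}

\subsection{Small orbits}

\begin{lemma}
\label{orbits}
Let a solvable group $H$ act faithfully and irreducibly on an $\F_p$-space $V$ of order $d^2$, with $V\cong\widehat V$. Then one of the following holds.
\begin{enumerate}
\item Some nonzero orbit has size $O(d)$.
\item $V=\F_{d^2}$ and $H$ is semilinear. With $U$ and $t$ as in \eqref{semilinear}, one has $|U|\le d+1$ and $|\End_H(V)|=|V|^{1/t}$.
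\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $H$ permutes $j\ge2$ direct summands of $V$. A vector in one summand has an orbit of size at most $jd^{2/j}$. This is $O(d)$ since $j\le2\log_2d$.

Now suppose $H$ is primitive, and let $U$ be a maximal abelian normal subgroup. It acts homogeneously. So it is cyclic and spans a field $\F_q$, with $V=\F_q^b$. By self-duality, a generator of $U$ is Galois conjugate to its inverse. Hence $|U|\le\sqrt q+1$. The centralizer $A$ of $U$ has index at most $\log_2q$ in $H$.

Let $P$ be the Fitting subgroup of $A$. By maximality, its characteristic abelian subgroups lie in $U$. So $P/U$ is abelian, with nondegenerate commutator pairing. Coset representatives are then linearly independent in $M_b(\F_q)$, giving $|P/U|\le b^2$. An element of $A$ acting trivially on $P/U$ induces an inner automorphism of $P$. It lies in $P$, since $P$ contains its centralizer in $A$. Thus $A/P$ embeds in ${\rm Aut}(P/U)$, and
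\[
|H|\le(\sqrt q+1)(\log_2q)\,b^{2+4\log_2b}.
\]
For $b\ge2$ this is $O(q^{b/2})=O(d)$, and (1) holds. For $b=1$ the group $A$ is abelian, so $A=U$. Then $\End_H(V)$ is the subfield of $\F_q$ fixed by $H/U$, and (2) holds.
\end{proof}

\subsection{The polynomial bound}

\begin{thm}
\label{main}
There is an absolute constant $c$ such that, for every $X\ge1$, at most $X^c$ irreducible solvable characters of $\G$, of any degree, have conductor at most $X$.
\end{thm}

\begin{proof}
We may assume $X\ge3$. Write $\chi=\Ind_K^\Q\theta$ with $K$ solvable and $\theta$ primitive of degree $d$, so that $D_\theta\le X$. Lemma~\ref{pairs} handles $d=1$ and allows $X^{O(1)}$ choices for $K$. Fix $K$ and suppose $d>1$.

Apply Lemma~\ref{tensor} and put $X_i=X^{d_i/d}$. Since $\sum d_i\le d$, we have $\prod X_i\le X$. For nonscalar $g$ we have $d-\re\theta(g)\ge d/4$. So Lemma~\ref{condrel} gives
\begin{equation}
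\label{factorbound}
D_\phi\le X_i^{8\phi(e)/d_i}\qquad\mbox{for every character $\phi$ of $G_i$.}
\end{equation}
Taking the regular character and using \eqref{mink}, we get
\begin{equation}
\label{degreebound}
n_Kd_i\le15\log X_i.
\end{equation}
Thus $\sum d_i\le15\log X$, and there are $X^{O(1)}$ choices for the sequence $(d_i)$. Fix one. By \eqref{degreebound}, a factor $e^{O(n_Kd_i)}$ is $X_i^{O(1)}$.

We claim that there are $X_i^{O(1)}$ choices for the field $M$ cut out by $\rho_i$. Write $V=V_i$ and $H=H_i$. In case (1) of Lemma~\ref{orbits}, some faithful monomial character $\phi_O$ has degree $O(d_i)$. The claim then follows from \eqref{factorbound} and Lemma~\ref{pairs}.

In case (2) we have $t\le2d_i$ and $|H|\le2d_it$. Put $F=M^V$. The cyclic extensions $E/K$ and $F/E$ are cut out by linear characters $\lambda$ with $D_\lambda\le X_i^{16}$. So there are $X_i^{O(1)}$ choices for $F$, and then at most $|H|$ choices for the simple module $V$.

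Let $\ff$ be the conductor of the abelian extension $M/F$. At each prime, at least half of the characters of $V$ have the full conductor exponent, so $|\ff|^{|V|/2}\le D_M$. Also $\prod|\fp|^{|V||H|/2}\le D_M$, the product being over primes of $K$ ramified in $M$. The ideal $\ff$ is $H$-stable. Rounding up its exponents gives an ideal $\fm$ of $K$ with $\ff\mid\fm\cO_F$ and, by \eqref{factorbound},
\[
|\fm|\le|\ff|^{1/|H|}\prod|\fp|\le X_i^{32/d_i}.
\]
There are $X_i^{O(1)}$ such $\fm$. Let $J$ be the narrow ray class group of $F$ modulo $\fm\cO_F$. We have $D_F\le X_i^{16t}$, $|\fm\cO_F|\le X_i^{64t}$, and $n_F\le30t\log X_i$. Hence $|J|\le X_i^{O(t)}$ by \eqref{hR} and \eqref{ray}. The field $M$ is determined by an element of $\Hom_H(J,V)$. If this space has dimension $j$ over $\End_H(V)$, then $J$ surjects onto $V^j$. Therefore
\[
|\Hom_H(J,V)|=|V|^{j/t}\le|J|^{1/t}\le X_i^{O(1)},
\]
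and the claim is proved.

By the claim and Lemma~\ref{tensor}(2), there are $\prod X_i^{O(1)}\le X^{O(1)}$ choices for the projective representation of $\theta$. Two characters $\theta$ and $\theta'$ with the same projective representation satisfy $\theta'=\theta\xi$ with $\xi$ linear. An upper-numbered ramification group acting trivially in both is killed by $\xi$. So $\ff(\xi)$ divides $\ff(\theta)\ff(\theta')$, and $D_\xi\le X^2$. Lemma~\ref{linear} finishes the proof.
\end{proof}

Rouse and Thorne \cite{RT} showed that a large Galois field of small root discriminant has an irreducible character of large degree. In the solvable case Theorem~\ref{main} gives a logarithmic bound.

\begin{cor}
A solvable Galois field $M\ne\Q$ of root discriminant $B$ has an irreducible character of degree $\gg\log n_M/\log B$.
\end{cor}

\begin{proof}
Let $r$ be the largest degree. Comparison with the regular character in Lemma~\ref{condrel} gives $D_\chi\le B^{2r}$ for each irreducible $\chi$. So $n_M=\sum\chi(e)^2\le r^2B^{2cr}$.
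\end{proof}

\section{Exact exponents in fixed degree}
\label{fixed}

\subsection{Bookkeeping}
Fix $n$, let $N$ be a positive integer, and let $S$ be the set of primes dividing $N\cdot n!$. Through \S\ref{fixedbounds}, all fields, characters, and Galois modules are unramified outside $S$ and infinity. The degrees of the fields and the orders of the modules are bounded in terms of $n$. Write $a\lesssim b$ if $a=O_{n,\epsilon}(N^\epsilon b)$ for all $\epsilon>0$.

For fixed $C$ one has $C^{|S|}\lesssim1$. By Rankin's method, the number of ideals supported on $S$ and of norm $N^{O_n(1)}$ is $\lesssim1$. So we may fix discriminants and conductors at no cost. Put $h_F[\ell]=|\Cl_F[\ell]|$. The number of characters of $\G_F$ of order dividing a bounded $\ell$ is $\lesssim h_F[\ell]$, and $h_F\lesssim D_F^{1/2}$.

For a finite $\G_K$-module $A$, let $h(A)=|H^1(\G_{K,S},A)|$, where $\G_{K,S}$ is the maximal quotient unramified outside $S$ and infinity. Put $A^*=\Hom(A,\overline{\Q}{}^\times)$.

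\begin{lemma}
\label{cohom}
One has $h(A)\lesssim h(A^*)$. If $A$ is a subquotient of the mod $\ell$ permutation module of $F/K$, with $\ell\le n$ prime, then $h(A)\lesssim h_F[\ell]$.
\end{lemma}

\begin{proof}
The Greenberg--Wiles formula \cite[\S2.3]{DDT} expresses $h(A)$ as the order of a subgroup of $H^1(\G_{K,S},A^*)$ times $O_n(|S|+1)$ bounded factors. This is the first statement. The long exact sequence gives $h(A')\lesssim h(A)$ for a submodule $A'$, and duality then gives the same for a quotient. Shapiro's lemma finishes the proof.
\end{proof}

\subsection{Upper bounds}
\label{fixedbounds}

\begin{thm}
\label{fixedupper}
Let $n\ge1$ and $\epsilon>0$.
\begin{enumerate}
\item There are $O_{n,\epsilon}(N^{1/2+\epsilon})$ solvable fields of degree $n$ and absolute discriminant $N$.
\item There are $O_{n,\epsilon}(N^{1+\epsilon})$ solvable monomial characters of $\G$ of degree $n$ and conductor $N$.
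\end{enumerate}
\end{thm}

\begin{proof}
We prove two statements by induction on $m$, for all $K$ with $mn_K\le n$ and all $1\le Y\le N$.
\begin{itemize}
\item[($a_m$)] The number of solvable $L/K$ of degree $m$ with $D_L/D_K\le Y$ is $\lesssim Y^{1/2}$.
\item[($b_m$)] The number of pairs $(F,\lambda)$ with $F/K$ solvable of degree $m$, $\lambda$ a linear character of $\G_F$, and $D_\lambda\le Y$ is $\lesssim Y$.
\end{itemize}
The theorem is the case $K=\Q$, $m=n$, $Y=N$.

Statement ($a_m$) implies ($b_m$). Indeed, for a given value of $D_F$ there are $\lesssim D_F^{1/2}$ fields, and by \eqref{ray} each carries $\lesssim D_F^{1/2}\cdot Y/D_F$ characters.

Statement ($a_1$) is trivial, so let $m>1$. Extensions with a proper intermediate field $K'$ are handled by induction, because
\[
(D_{K'}/D_K)^{1/2}(D_L/D_{K'})^{1/2}=(D_L/D_K)^{1/2}.
\]
Primitive extensions which are not doubly transitive are handled by Lemma~\ref{halving} and ($b_{m'}$) for $m'<m$.

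It remains to count doubly transitive extensions. In the notation of \S\ref{primext} there is one orbit $O$. The field $F=M^{VH_\lambda}$ has degree $m-1$ over $K$, and $D_F\le Y$ by \eqref{orbitprod}. There are $O_n(1)$ possibilities for $G$, so we fix it. For $m=2$ we have $F=K$, and the count is $\lesssim h_K\lesssim Y^{1/2}$. Three cases are left.

\emph{The case $p$ odd.} The stabilizer of $\{\lambda,\lambda^{-1}\}$ defines a subfield $F^+$ of index two in $F$. Fix its discriminant. By induction there are $\lesssim(D_{F^+}/D_K)^{1/2}$ choices for $F^+$.

The kernel of $H$ on the pairs $\{\mu,\mu^{-1}\}\subseteq O$ is $H\cap\{\pm1\}$. Two homomorphisms $\G_K\to H$ which agree modulo this kernel differ by a character of order at most two. So $F^+$ leaves $\lesssim h_K\lesssim D_K^{1/2}$ choices for $F$.

The character $\lambda$ has order $p$ and is inverted by $\Gal(F/F^+)$. The number of such characters is $\lesssim|\Cl_F[p]^-|$. This minus part lies in the kernel of the norm to $\Cl_{F^+}$, which has order at most $2h_F/h_{F^+}$. The ratio $R_F/R_{F^+}$ is bounded below in terms of $n$ \cite{FS}, and the quadratic character $\eta$ of $F/F^+$ has $L(\eta,1)\lesssim1$. The class number formula therefore gives $h_F/h_{F^+}\lesssim(Y/D_{F^+})^{1/2}$. The three counts multiply to $Y^{1/2}$.

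\emph{The case $m=2^k$ with $k\ge3$.} Here $H$ is semilinear, and we use \eqref{semilinear}. We show that there are $\lesssim Y^{1/4}$ choices for $M^V$, and then $\lesssim Y^{1/4}$ choices for $M$.

An element of $H$ outside $U$ fixes at most $2^{\lfloor k/2\rfloor}$ vectors in $V$, and equally many in $\widehat V$. So it moves at least $2^k-2^{\lfloor k/2\rfloor}\ge2k\ge2t$ points of $O$. Lemma~\ref{condrel}, applied to the permutation characters of $E$ and $F$, gives
\[
D_F\ge D_K^{2^k-1-2t}D_E^2.
\]
There are $\lesssim h_K[t]$ choices for $E$, and then $\lesssim h_E[|U|]$ choices for $M^V$. For $k\ge4$ we have $2^k-1-2t\ge2$, so the product is $\lesssim(D_KD_E)^{1/2}\le Y^{1/4}$. For $k=3$ the numbers $t$ and $|U|=7$ are coprime and $h_K$ divides $th_E$. So the product is $\lesssim h_E\lesssim D_E^{1/2}\le Y^{1/4}$.

Next, $V$ and $\widehat V$ have no common constituent as $U$-modules. Otherwise $|U|$ would divide $2^i+1$ for some $i\le k/2$. The index $j=(2^k-1)/|U|$ would then be at least $2^{k/2}-1$. But transitivity forces $j$ to divide $t$, and hence to divide $\gcd(k,2^k-1)$. This gcd is less than $2^{k/2}-1$ for all $k\ge3$.

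Since $U$ is normal of odd order, the permutation module $\F_2[O]$ has an $H$-stable direct summand $P\oplus P'$, where $P$ and $P'$ collect the $U$-constituents occurring in $V$ and in $\widehat V$ respectively. Self-duality of $\F_2[O]$ gives $P'\cong P^*$, and $V$ embeds in $P$. By Lemma~\ref{cohom},
\[
h(V)^2\lesssim h(P)h(P')\lesssim h_F[2]\lesssim Y^{1/2}.
\]
Given $M^V$, the number of choices for $M$ is $\lesssim h(V)\lesssim Y^{1/4}$.

\emph{The case $m=4$.} Here we follow the idea of Kl\"uners \cite{Kl}. The field $F$ is cubic over $K$, and $U$ has order three. Let $\alpha$ be the number of fields $E$ which occur. Let $\beta(E)$ count the $F$ occurring with a given $E$, and let $\gamma(F)$ count the $L$ occurring with a given $F$. Then $\alpha\lesssim h(\F_2)$, $\beta(E)\lesssim h(U)$, and $\gamma(F)\lesssim h(V)$. Now $\F_2[O]=\F_2\oplus V$, and $U$ is the middle composition factor of $\F_3[O]$. Lemma~\ref{cohom} gives
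\[
\alpha\,\beta(E)\,\gamma(F)\lesssim h_F[2]\,h_F[3]\le h_F\lesssim Y^{1/2}.
\]
Dividing by $\alpha\beta(E)$ and summing over $E$ and $F$ gives $\sum\gamma(F)\lesssim Y^{1/2}$.
\end{proof}

\subsection{Lower bounds}
We use moduli whose unit groups have small exponent. The device goes back to Erd\H{o}s \cite{Erd}, and Ambrose \cite{Amb} used it in connection with Rohrlich's counting problem.

\begin{thm}
\label{fixedlower}
Let $n\ge1$ and $\epsilon>0$. For infinitely many $N$, at least $N^{1-\epsilon}$ irreducible subnormally monomial characters have degree $n$ and conductor $N$. Moreover $|\cL_n^{\rm sub}(B)|\ge B^{1.7n}$ for all large $B$.
\end{thm}

\begin{proof}
Put $\vartheta=0.2961$. By Baker and Harman \cite{BH}, at least $x/(\log x)^{O(1)}$ primes $p\le x$ have all prime factors of $p-1$ at most $x^\vartheta$. Fix a Galois field with group $(\Z/n)^2$. Each unramified prime splits completely in one of its cyclic subfields of degree $n$. So one such subfield $K$ has a set $\mathcal P$ of $x^{1-o(1)}$ prime ideals, of norms $x^{1-o(1)}$, lying over distinct split primes $p$ of the above kind.

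Let $k=\lfloor x^\vartheta\rfloor$ and let $\ff$ be a product of $k$ distinct members of $\mathcal P$. The exponent of $(\cO_K/\ff)^\times$ is at most $x^{\pi(x^\vartheta)}=x^{o(k)}$. Since $\cO_K^\times$ has $n$ generators, $\iota(\ff)=x^{k-o(k)}$. Hence one of the $2^k$ divisors $\ff'$ of $\ff$ is the exact conductor of $x^{k-o(k)}$ characters. By \eqref{ray}, $\ff'$ has $k-o(k)$ prime factors.

No nontrivial automorphism of $K$ fixes $\ff'$. So these characters induce to distinct irreducible characters of conductor $N=D_K|\ff'|\le D_Kx^k$. This proves the first statement. There are $x^{(1-\vartheta-o(1))k}$ choices for $\ff$, and each $\ff'$ arises from $x^{o(k)}$ of them. Altogether we get $x^{(2-\vartheta-o(1))k}$ characters of conductor at most $D_Kx^k$. The second statement follows, as $2-\vartheta>1.7$.
\end{proof}

\section{Exact exponents in large degrees}
\label{asymp}

We now fix the cutoff $B$ and let $n$ grow. The letter $C$ denotes constants depending only on $\epsilon$, and $\omega(\ff)$ is the number of primes dividing $\ff$.

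\subsection{Cyclic towers}
The group $(\cO_K/\ff)^\times$ has $2$-rank at most $n_K+\omega(\ff)$. So at most $4^{n_K}h_K2^{\omega(\ff)}$ quadratic extensions $L/K$ have conductor $\ff$. Writing $\ff_L$ for the conductor, we get
\begin{equation}
\label{quadsum}
\sum_{[L:K]=2}|\ff_L|^{-1-\epsilon}\le4^{n_K}h_K\zeta(1+\epsilon)^{2n_K}.
\end{equation}

\begin{lemma}
\label{towers}
One has $\sum_KD_K^{-1-\epsilon}\le C^n$, where $K$ runs over fields of degree $n$ reached from $\Q$ by a tower of cyclic extensions.
\end{lemma}

\begin{proof}
Put $w(K)=A^{n_K}D_K^{1+\epsilon}$ with $A\ge1$. If $L/K$ is cyclic of prime degree $p$ and conductor $\ff$, then $w(L)/w(K)=(w(K)|\ff|^{1+\epsilon})^{p-1}$. By \eqref{ray}, all odd $p$ together contribute at most $2^{n_K}h_K\zeta(1+\epsilon)^{n_K}/w(K)$ to $\sum_Lw(K)/w(L)$. The contribution of $p=2$ is at most \eqref{quadsum} divided by $w(K)$. By \eqref{hR}, the total is at most $1/2$ once $A$ is large in terms of $\epsilon$. Summing over towers gives $\sum_Kw(\Q)/w(K)\le2$.
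\end{proof}

\subsection{Units in large degree}
The construction in Theorem~\ref{fixedlower} depends on there being few units. The next lemma limits it when the unit rank is large. The treatment of large primes adapts the familiar argument of counting divisors of $u-1$, as in \cite{Mat}.

For small primes we use the basic inequality of Tsfasman and Vl\u{a}du\c{t} \cite{TV}, which extends one of Ihara. Under the Riemann hypothesis it implies that, for each fixed $z$,
\begin{equation}
\label{basic}
\limsup_{D_K\to\infty}\ \frac1{\log D_K}\sum_{|\fp|<z}\frac{\log|\fp|}{|\fp|^{1/2}-1}\le\frac12.
\end{equation}

\begin{lemma}
\label{units}
Assume the Riemann hypothesis for Dedekind zeta functions. Let $B\ge B_0(\epsilon)$ and $n\ge n_0(B,\epsilon)$. Then every field $K$ of degree $n$ and every $Y\ge1$ with $D_KY\le B^n$ satisfy
\[
\sum_{|\ff|\le Y}\iota(\ff)\le B^{\epsilon n}Y^{3/2}.
\]
\end{lemma}

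\begin{proof}
For $n\ge6$ the unit rank $r$ is at least $n/3$. By \eqref{hR} there is $T\geq 1$, depending only on $B$, with $T^r/R_K\ge B^n$. The logarithms of the normalized absolute values of units at $r$ of the infinite places form a lattice of covolume $R_K$. So some cube of side $T$ contains the images of a set $\cU$ of at least $B^n$ units. For distinct $u,u'\in\cU$, the norm of $u-u'$ has absolute value at most $2^ne^{2rT}\le e^{3nT}$.

Put $z=e^{3T}$, and call an ideal \emph{rough} if all its prime factors have norm at least $z$. Then $u-u'$ has at most $n$ rough prime factors, counted with multiplicity. So it has at most $2^n$ rough divisors.

Let $\nu(\fg)$ be the number of pairs in $\cU^2$ which are congruent modulo $\fg$. By Cauchy--Schwarz, $\cU$ meets at least $|\cU|^2/\nu(\fg)$ residue classes. Hence $\iota(\fg)\le|\fg|\,\nu(\fg)/|\cU|^2$. Separating equal from unequal pairs, we get for $1\le W\le B^n$ that
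\[
\sum_{\fg\ {\rm rough},\ |\fg|\le W}\iota(\fg)\le W\left(\frac{\zeta(3/2)^nW^{3/2}}{|\cU|}+2^n\right)\le5^nW^{3/2}.
\]
Write a general ideal as $\ff=\fa\fg$, with $\fg$ rough and all primes of $\fa$ of norm below $z$. Since $\iota(\fa\fg)\le|\fa|\,\iota(\fg)$, taking $W=Y/|\fa|$ gives
\[
\sum_{|\ff|\le Y}\iota(\ff)\le5^nY^{3/2}\sum_\fa|\fa|^{-1/2}\le5^nY^{3/2}\exp\Bigg(\sum_{|\fp|<z}\frac1{|\fp|^{1/2}-1}\Bigg).
\]
Primes of norm below $e^{2/\epsilon}$ contribute at most $Cn$ to the last sum. For large $n$, \eqref{basic} shows that the others contribute at most $(\epsilon/2)\log D_K\le(\epsilon/2)n\log B$. The lemma follows for $B$ large.
\end{proof}

\subsection{The exponent $3/2$}

\begin{thm}
\label{large}
Let $\epsilon>0$, $B\ge B_0(\epsilon)$, and $n\ge n_0(B,\epsilon)$.
\begin{enumerate}
\item If the Riemann hypothesis holds for Dedekind zeta functions, then $|\cL_n^{\rm sub}(B)|\le B^{(3/2+\epsilon)n}$.
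\item If $n$ is a power of $2$, then unconditionally $|\cL_n^{\rm sub}(B)|\ge B^{(3/2-\epsilon)n}$.
\end{enumerate}
\end{thm}

\begin{proof}
We may assume $\epsilon<1/10$. It suffices to prove the bounds with a fixed multiple of $\epsilon$ and up to factors $C^n$, since these are absorbed for large $B$.

For (1), sum over the fields $K$ of Lemma~\ref{towers} with $D_K\le B^n$. By \eqref{ray}, Lemma~\ref{units}, and \eqref{hR},
\[
|\cL_n^{\rm sub}(B)|\le\sum_K2^nh_KB^{\epsilon n}(B^n/D_K)^{3/2}\le C^nB^{(3/2+3\epsilon)n}\sum_KD_K^{-1-\epsilon}.
\]
Lemma~\ref{towers} now gives (1).

For (2), fix a real quadratic field with an infinite totally real $2$-class field tower, as provided by Golod and Shafarevich. Let $\beta$ be its root discriminant. The tower is a pro-$2$ Galois extension of $\Q$. So it contains a Galois field $F$ of degree $f=n/2$, and $D_F\le\beta^f$. By \eqref{hR}, $h_F$ and $R_F$ are at most $C^f$. Put $T=\lfloor B^2/(12\beta^2)\rfloor$ and $Q=T^f$. We induce class group characters from CM quadratic extensions of $F$.

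\emph{Many fields.} Some cube of side $T$ contains at least $Q/\sqrt{D_F}$ points of $\cO_F$. Translating, we get at least $C^{-f}Q$ integers $\alpha$ with all conjugates in $[T,3T]$. Each field $K=F(\sqrt{-\alpha})$ has $|\ff_K|\le12^fQ$, and hence $D_K\le B^n$.

Suppose distinct $\alpha$ and $\alpha'$ give the same $K$. Then $y=\sqrt{-\alpha}-\sqrt{-\alpha'}$ generates $K$ and $y^2\in\cO_F$, so $\ff_K$ divides $4y^2$. Thus $y$ has absolute value at least $|\ff_K|^{1/2f}/2$ at one of the $f$ complex places. The numbers $\sqrt{-\alpha}$ are purely imaginary of size at most $\sqrt{3T}$ at each place. By packing, at most $C^f(Q/|\ff_K|)^{1/2}$ values of $\alpha$ give $K$.

By \eqref{quadsum}, the fields with $|\ff_K|\le Q^{1-4\epsilon}$ account for at most $C^fQ^{1-\epsilon}$ values of $\alpha$. For large $B$ this is under half of them. So at least $C^{-f}Q^{1-2\epsilon}$ of our fields have $|\ff_K|>Q^{1-4\epsilon}$.

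We discard those $K$ whose quadratic character is fixed by a nontrivial element of $\Gal(F/\Q)$, and hence by an involution $g$. For such a field, $\ff_K$ is an ideal of $F^g$ times a squarefree product of primes ramified in $F/F^g$. This allows $C^fQ^{1/2+\epsilon}$ conductors. Since $2^{\omega(\ff_K)}\le C^fQ^\epsilon$, we discard at most $C^fQ^{1/2+2\epsilon}$ fields. At least $C^{-f}Q^{1-2\epsilon}$ remain.

\emph{Many characters.} Each remaining $K$ is a tower of normal extensions of $\Q$. So a theorem of Stark \cite[Theorem~1]{Sta} says that the residue of $\zeta(K,s)$ at $s=1$ is $\gg1/(nD_K^{1/n})$. Also $R_K\le2^fR_F$. The class number formula gives
\[
h_K\ge C^{-f}Q^{1/2-2\epsilon}/(nB).
\]
Let $\sigma$ generate $\Gal(K/F)$. The number $a$ of $\sigma$-invariant ideal classes is at most $h_F2^{f+\omega(\ff_K)}\le C^fQ^\epsilon$ by the ambiguous class number formula. Moreover $h_K[2]\le a^2$, because the kernel and image of $1+\sigma$ on $\Cl_K[2]$ are invariant. So at most $a^3\le C^fQ^{3\epsilon}$ characters $\lambda$ of $\Cl_K$ have $(\lambda/\lambda^\sigma)^2=1$. At least $h_K/2$ characters are left.

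For one of these, let $\theta=\Ind_K^F\lambda$, and let $\eta$ be the quadratic character of $K/F$. Then
\[
\theta\overline\theta=1+\eta+\Ind_K^F(\lambda/\lambda^\sigma),
\]
and the last summand is irreducible. So $\theta$ is irreducible and determines $K$. Its conjugates under $\Gal(F/\Q)$ are therefore distinct. Hence $\chi=\Ind_K^\Q\lambda$ is irreducible, of degree $n$ and conductor $D_K\le B^n$. It is subnormally monomial, and it arises from at most $n$ pairs $(K,\lambda)$. Thus
\[
|\cL_n^{\rm sub}(B)|\ge C^{-f}Q^{3/2-4\epsilon}/(n^2B).
\]
Since $Q\ge C^{-n}B^n$, this gives (2).
\end{proof}

\subsection{Concluding speculation}
Lemma~\ref{units} holds for every field of large degree, whatever its Galois group. So the upper bound in Theorem~\ref{large} would extend to all monomial types if Lemma~\ref{towers} held for all fields of degree $n$. That would be a uniform version of the conjecture that fields of a given degree grow linearly with the discriminant. We have no proof of it, and none that primitive characters of degree greater than one contribute less. We nonetheless expect $3/2$ to be the exponent for all irreducible Artin $L$-functions of large $2$-power degree and bounded root conductor.

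\end{document}
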